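\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eone}{\boldsymbol{e}^{}_{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[Lebesgue diffraction without hidden spectrum]
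{Typical systems with Lebesgue diffraction \\[2mm]
have no hidden spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for a generic shift-invariant measure on
$\{\pm1\}^{\ZZ^d}$ with pure Lebesgue diffraction, the coordinate
functions and the constant form an orthonormal basis of the whole
$L^2$-space. The diffraction spectrum of such a system is thus its
entire non-trivial dynamical spectrum, with multiplicity. In particular,
Banach's problem on simple Lebesgue spectrum can be solved with a
two-valued function, and solutions are typical among the systems
homometric to coin tossing. Corresponding results hold for continuous
diffraction densities under a mild non-degeneracy condition, for pairwise
independent fields over any compact alphabet, and for point processes in
$\RR^d$ homometric to the Poisson process. As a consequence, a typical
member of each of these lattice classes is uniquely determined by its
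three-point statistics.
\end{abstract}

\maketitle

\section{Introduction}

Two spectra are attached to a stationary distribution of scatterers. The
dynamical spectrum describes how translations act on all square
integrable observables. The diffraction spectrum is the part that belongs
to the observables which are linear in the scattering strengths, and it
is the part that an experiment records. One of them is pure point exactly
when the other one is \cite{BL,LMS}. In the presence of continuous
components, diffraction can miss entire spectral types \cite{BE,EM}, and
one recovers them by also considering the diffraction of factors
\cite{BLE}.

The loss of information looks most severe when the diffraction measure is
Lebesgue measure. This happens for coin tossing, for the Rudin--Shapiro
sequence and for systems of any intermediate entropy \cite{BG,HB}. Baake
and Ward \cite{BW} added Ledrappier's shift and the
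$(\times2,\times3)$-shift to the list. They ended by asking whether,
perhaps under a mild extra condition, the two spectra are again closely
related in the Lebesgue case. They also showed that some of their
examples can be told apart by higher correlations, which leads one to ask
how much more than diffraction is needed to determine a structure.

The closest relation one could hope for is that the linear observables
are already dense in $L^2$. For real weights with pure Lebesgue
diffraction, this says that the translates of one function form an
orthonormal basis of the functions of mean zero. Whether any
probability-preserving transformation has such a function is the problem
of simple Lebesgue spectrum, which goes back to Banach and Rokhlin
\cite{Ro,U}. After partial results on Lebesgue components, on other groups
and on flows \cite{G,MN,P}, it was recently solved in \cite{O1}, by
the construction of a diffeomorphism of the $3$-torus. The function
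obtained there is only asserted to be square integrable. To get a
translation bounded Dirac comb, it would have to be bounded, and to get a
subshift with finitely many weights, it would have to take finitely many
values.

The aim of this paper is to prove that this closest relation not only
occurs for subshifts, but is the rule. Among all shift-invariant measures
on $\{\pm1\}^{\ZZ^d}$ with the autocorrelation of coin tossing, those for
which $1$ and the coordinates $w_x$ form an orthonormal basis of $L^2$
are a dense $G_\delta$ (Corollary~\ref{cor:coin}). This is a case of
Theorem~\ref{thm:main}, which covers all finite alphabets and all
continuous diffraction densities that contain some white noise, in a
sense made precise below. The last condition cannot simply be dropped.
Over any compact alphabet, every square integrable function of a generic
pairwise independent field is a sum of single-site functions
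(Theorem~\ref{thm:pairwise}). For a generic point process with the
diffraction of the Poisson process, every square integrable function is a
constant plus a limit of linear statistics (Theorem~\ref{thm:poisson}).
In the lattice cases, this settles the inverse problem for typical
structures: they are determined, among all probability measures, by their
three-point statistics (Theorem~\ref{thm:three}).

The proofs use only standard results from probability theory, but they
owe several ideas to other work. Making different local states
distinguishable by their frequencies is a theme of \cite{O1}. The
construction of flat Littlewood polynomials in \cite{O2} uses a scalar
martingale whose Fourier modes are pairwise non-parallel, and the fact
that such modes can be placed independently on the circle.
Section~\ref{sec:group} develops a group-valued version of these two
devices. The use of continuity points in Lemma~\ref{lem:baire} is
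borrowed from convex integration; compare \cite{DS}.

\section{Diffraction and homometry classes}\label{sec:classes}

Fix $d\ge1$, and write $\TT=\RR/\ZZ$ and $\ee(t)=\exp(2\pi i t)$. Given an
alphabet $A$, the shift acts on $A^{\ZZ^d}$ by $(\alpha^z w)_x=w_{x+z}$.
A \emph{field} is a random configuration with shift-invariant law, and a
function is \emph{local} if it depends on finitely many coordinates.
Spaces of probability measures carry the weak topology.

Let $w$ be a field, and let $F\colon A\to\RR^q$ be such that $F(w_0)$ is
square integrable. For column vectors, put
$\Cov(a,b)=\EE\,(a-\EE a)(b-\EE b)^{T}$. We say that $F(w)$ has
\emph{spectral density} $\rho$ if
\begin{equation}\label{eq:density}
   C(x)\,:=\,\Cov\bigl(F(w_x),F(w_0)\bigr)
   \,=\int_{\TT^d}\ee(x\cdot\xi)\,\rho(\xi)\dd\xi
   \qquad\text{for all } x\in\ZZ^d .
\end{equation}
The matrices $\rho(\xi)$ are Hermitian and positive semi-definite, with
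$\rho(-\xi)=\overline{\rho(\xi)}$. Inequalities between matrices are
meant in the sense of Hermitian forms. When $q=1$ and the field is
ergodic, the Dirac comb $\sum_x F(w_x)\,\delta_x$ almost surely has the
diffraction measure $(\EE F(w_0))^2\,\delta_{\ZZ^d}+\rho\,\lambda$, where
$\lambda$ is Lebesgue measure; see \cite{BBM,BW}.

If $\EE F(w_0)=0$ and $\eta I\le\rho\le\kappa I$, Parseval's identity
gives
\begin{equation}\label{eq:riesz}
   \eta\sum_x|a_x|^2\,\le\,\EE\,\Bigl|\sum_x a_x\cdot F(w_x)\Bigr|^2
   \le\,\kappa\sum_x|a_x|^2
\end{equation}
for finitely supported $(a_x)$. By duality, every square integrable
random variable $Z$ satisfies
\begin{equation}\label{eq:bessel}
   \sum_x\bigl|\Cov\bigl(F(w_x),Z\bigr)\bigr|^2
   \,\le\,\kappa\,\|\Pi Z\|_2^2\,\le\,\kappa\,\|Z\|_2^2 ,
\end{equation}
where $\Pi$ projects onto the closed span of $1$ and the $F_i(w_x)$.

Now let $A$ be finite, with a strictly positive probability vector $p$,
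and normalise $F$ by $\EE_p F=0$ and $\EE_p\,FF^T=I$. The
\emph{homometry class} $\cH(C)$ consists of all invariant probability
measures with one-site marginal $p$ for which $F(w)$ has the covariance
function $C$. It is compact and convex. For $q=1$, it is defined by the
composition and the (ensemble averaged) diffraction. For $q=|A|-1$, it is
defined by all two-site marginals. We call $C$ \emph{admissible} if
\begin{itemize}
\item it has a continuous spectral density $\rho$, and
\item there are $\eta\in(0,1)$ and an invariant measure $\mu_1$ with
marginal $p$, whose covariance function $C_1$ satisfies
$C(x)=(1-\eta)\,C_1(x)$ for all $x\ne0$.
\end{itemize}
In this case, $\cH(C)$ contains $(1-\eta)\mu_1+\eta\, p^{\ZZ^d}$, and
$\rho\ge\eta I$. The covariance of the Bernoulli measure, with $\rho=I$,
is admissible for every $\eta$. More generally, take any field with
marginal $p$ and continuous spectral density, and resample each site
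independently from $p$ with a positive probability, however small. The
result has an admissible covariance. This operation is a form of the
Bernoullisation of \cite{BG}.

Our genericity statements will all come from the following observation.
It says that it suffices to linearise a fixed fraction of any observable
by an arbitrarily small change of the measure. We write $\|\cdot\|_\mu$
for the norm of $L^2(\mu)$, and work with real functions.

\begin{lemma}\label{lem:baire}
Let $\cC$ be a $G_\delta$ set of probability measures on a Polish space.
Let $\cA$ and $\cL$ be vector spaces of real Borel functions, both
containing the constants. Assume that a countable subset of $\cA$ is
dense in $L^2(\mu)$ for every $\mu\in\cC$, and that
$\mu\mapsto\|r-\ell\|_\mu$ is finite and continuous on $\cC$ for all
$r\in\cA$ and $\ell\in\cL$. Let $\Pi_\mu$ be the projection onto the
closure of $\cL$ in $L^2(\mu)$.

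Suppose that there is a $c\in(0,1]$ such that, for all $\mu\in\cC$ and
$r\in\cA$ with $\mu(r)=0$, some sequence $\mu_k\to\mu$ in $\cC$ satisfies
\begin{equation}\label{eq:gain}
   \liminf_{k\to\infty}\,\|\Pi_{\mu_k}r\|_{\mu_k}^2\,\ge\,c\,\|r\|_\mu^2 .
\end{equation}
Then, the measures $\mu$ for which $\cL$ is dense in $L^2(\mu)$ form a
dense $G_\delta$ in $\cC$.
\end{lemma}

\begin{proof}
For $f\in\cA$, the function $D_f(\mu)=\inf_{\ell\in\cL}\|f-\ell\|_\mu$ is
upper semicontinuous. Its zero set is thus a $G_\delta$, and its points
of continuity form a dense $G_\delta$. Let $\mu$ be such a point and let
$\delta>0$. Choose $\ell\in\cL$ with $\mu(f-\ell)=0$ and
$\|f-\ell\|_\mu<D_f(\mu)+\delta$, and then $r\in\cA$ with $\mu(r)=0$ and
$\|f-\ell-r\|_\mu<\delta$. With $\mu_k$ as in \eqref{eq:gain}, we have
$D_f(\mu_k)\le\|f-\ell-r\|_{\mu_k}+\|r-\Pi_{\mu_k}r\|_{\mu_k}$. In the
limit,
\[
   D_f(\mu)\,\le\,\delta+\sqrt{1-c}\;\bigl(D_f(\mu)+2\delta\bigr).
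\]
As $\delta$ was arbitrary, $D_f(\mu)=0$. Now intersect the zero sets,
with $f$ in the countable dense subset.
\end{proof}

\section{Spectra of group-valued sequences}\label{sec:group}

Let $H$ be a non-trivial finite Abelian group, and let $H^*$ be the set
of its non-trivial characters. A stationary sequence $(\varphi_n)$ in $H$
has one spectral measure for each $\chi\in H^*$, namely that of
$\chi(\varphi_n)$. We show here that, up to a small error and a common
rearrangement of the frequencies, these measures can be prescribed
freely. We first parametrise $H$, approximately, by a torus.

\begin{lemma}\label{lem:martingale}
For every $\delta>0$, there are an integer $D$ and trigonometric
polynomials $\pi_h\colon\TT^D\to[0,1]$, for $h\in H$, with
$\sum_h\pi_h=1$ and the following properties. Write
\[
   Z_\chi(y)\,=\sum_{h\in H}\pi_h(y)\,\chi(h)\,
   =\sum_{k\in K_\chi}c_k\,\ee(k\cdot y),
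\]
where $K_\chi\subset\ZZ^D$ is the Fourier support of $Z_\chi$.
\begin{enumerate}
\item For each $b\in H$, there is a $y_b\in\TT^D$ with
$\pi_h(y+y_b)=\pi_{h+b}(y)$ for all $h$ and $y$.
\item The sets $K_\chi$ with $\chi\in H^*$ are pairwise disjoint, and
$K_{\bar\chi}=-K_\chi$. Each of their elements is non-zero, with last
non-zero coordinate $\pm1$.
\item One has $1-\delta\le\sum_{k\in K_\chi}|c_k|^2\le1$ for all
$\chi\in H^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi_1,\chi_2,\ldots$ be a sequence in which each element of $H^*$
occurs infinitely often. Start from $\pi^{0}_h=1/|H|$, and set
\[
   \pi^{i}_h\,=\,\pi^{i-1}_h\Bigl(1+\tfrac12\Real\Bigl[\ee(y_i)
   \bigl(\chi_i(h)-Z^{i-1}_{\chi_i}\bigr)\Bigr]\Bigr),
   \qquad\text{where } Z^{i}_\chi=\sum_h\pi^{i}_h\,\chi(h).
\]
Since $|\chi_i(h)-Z^{i-1}_{\chi_i}|\le2$, each $\pi^i$ is a probability
vector, and its entries are trigonometric polynomials in
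$y_1,\ldots,y_i$. The modes added in step $i$ have $i$th coordinate
$\pm1$. Define the $i$th coordinate of $y_b$ by
$\ee((y_b)_i)=\chi_i(b)$. Then, (1) follows by induction. It implies
$Z^i_\chi(y+y_b)=\overline{\chi(b)}\,Z^i_\chi(y)$, so that a mode $k$ can
only occur in $Z^i_\chi$ if $\prod_n\chi_n^{k_n}=\bar\chi$. Together with
$Z^i_{\bar\chi}=\overline{Z^i_\chi}$, this gives (2).

When the $y_i$ are independent and uniform, $(\pi^i)$ is a bounded
martingale. It converges almost surely and in $L^2$ to a probability
vector $\pi^\infty$. Consequently,
\[
   \tfrac18\,\EE\Bigl[(\pi^{i-1}_h)^2\,
   \bigl|\chi_i(h)-Z^{i-1}_{\chi_i}\bigr|^2\Bigr]
   \,=\,\EE\,\bigl|\pi^i_h-\pi^{i-1}_h\bigr|^2\,\longrightarrow\,0 .
\]
So, almost surely, $Z^\infty_\chi=\chi(h)$ whenever $\pi^\infty_h>0$, and
hence $|Z^\infty_\chi|=1$. Thus $\EE|Z^i_\chi|^2\to1$, and we take
$\pi=\pi^D$ with $D$ large.
\end{proof}

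\begin{prop}\label{prop:spectra}
Let $M=(M_\chi)_{\chi\in H^*}$ be a random vector with finitely many
values, such that $M_\chi\ge0$ and $\EE M_\chi=1$ for all $\chi$. For
every $\delta>0$, there are a step function $m=(m_\chi)$ on
$(0,\frac12)$, with values in the range of $M$, and a stationary sequence
$(\varphi_n)_{n\in\ZZ}$ in $H$, whose law does not change when a constant
is added to all terms, such that the following holds.
\begin{enumerate}
\item For $t$ uniform in $(0,\frac12)$, the law of $m(t)$ is within
$\delta$ of that of $M$ in total variation.
\item For $\chi\in H^*$, one has
$\EE\,\chi(\varphi_n-\varphi_0)=\int_\TT\ee(nt)\,g_\chi(t)\dd t$, where
\[
   0\le g_\chi\le m_\chi+\delta\ \text{ a.e.\ on } (0,\tfrac12)
   \qquad\text{and}\qquad
   \int_0^{1/2}|g_\chi-m_\chi|\dd t\,\le\,\delta .
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\delta<1$. Apply Lemma~\ref{lem:martingale} with
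$\delta'=\delta/10$. Let $K$ be the union of the $K_\chi$ with
$\chi\in H^*$, and let $K^+$ consist of those $k\in K$ whose last
non-zero coordinate is $+1$. The elements of $K^+$ are primitive and
pairwise non-parallel.

Cut $(0,\frac12)$ into $Q$ equal intervals, and let $m$ be given by an
independent copy of $M$ on each of them. Extend $m$ to $\TT$ by
$m_\chi(-t)=m_{\bar\chi}(t)$. For $k\in K_\chi$, write $m_k=m_\chi$,
which is well defined because the $K_\chi$ are disjoint. Then,
$m_{-k}(-t)=m_k(t)$. Consider
\[
   W(\theta)\,=\prod_{k\in K^+}m_k(k\cdot\theta),\qquad\theta\in\TT^D,
\]
which is bounded independently of $Q$. For $k\in K^+$, the image of
$W(\theta)\dd\theta$ under $\theta\mapsto k\cdot\theta$ has density
$m_k G_k$, where $G_k(t)$ is the average of
$\prod_{k'\in K^+\setminus\{k\}}m_{k'}(k'\cdot\theta)$ over the coset
$\{k\cdot\theta=t\}$. We claim that
\begin{equation}\label{eq:second}
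   \EE\int_\TT(G_k-1)^2\dd t\,\longrightarrow\,0
   \qquad\text{as } Q\to\infty .
\end{equation}
Indeed, $\int G_k^2$ is the Haar integral of
$\prod_{k'\ne k}m_{k'}(k'\cdot\theta)\,m_{k'}(k'\cdot\theta')$ over the
connected group $\{(\theta,\theta')\mid k\cdot\theta=k\cdot\theta'\}$,
whose annihilator is $\ZZ\,(k,-k)$. For $k',k''\in K^+\setminus\{k\}$,
this annihilator does not contain $(k',\pm k'')$. If $k'\ne k''$, it
contains neither $(k'\pm k'',0)$ nor $(0,k'\pm k'')$. So, for almost all
$(\theta,\theta')$, the arguments in the product are distinct, even up to
sign. For large $Q$, the factors then come from different copies of $M$,
and the product has expectation $1$. Dominated convergence gives
$\EE\int G_k^2\to1$. In the same way, $\EE\int G_k\to1$, and
\eqref{eq:second} follows.

By \eqref{eq:second} and the law of large numbers, we can fix
realisations of $m$, one for each $Q$, such that $G_k\to1$ in $L^2$ for
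all $k\in K^+$, while the law of $m(t)$ on $(0,\frac12)$ tends to that of
$M$. Then, $\int_\TT m_\chi\to1$ and $\int W\to1$. Let $\nu$ be the
restriction of $(1+\delta')^{-2}\,W(\theta)\dd\theta$ to the set where
$G_k(k\cdot\theta)\le1+\delta'$ for all $k\in K^+$. The Haar measure of
this set tends to $1$. For large $Q$, the total mass $|\nu|$ thus lies in
$[1-3\delta',1]$. By construction, the image of $\nu$ under
$\theta\mapsto k\cdot\theta$ has a density $\nu_k\le m_k$ for all
$k\in K^+$, and by symmetry for all $k\in K$.

With probability $|\nu|$, draw $\theta$ from $\nu/|\nu|$ and $y$
uniformly from $\TT^D$, and then draw the $\varphi_n$ independently with
laws $\pi(y+n\theta)$. With the remaining probability, let the
$\varphi_n$ be independent and uniform. This sequence is stationary, and
its law is invariant under the addition of constants by
Lemma~\ref{lem:martingale}(1). For $n\ne0$, integration over $y$ gives
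$\EE\,\chi(\varphi_n-\varphi_0)=\sum_{k\in K_\chi}|c_k|^2
\int\ee(n\,k\cdot\theta)\dd\nu(\theta)$. Hence,
\[
   g_\chi\,=\sum_{k\in K_\chi}|c_k|^2\,\nu_k\,+\,
   \Bigl(1-|\nu|\sum_{k\in K_\chi}|c_k|^2\Bigr)\,\le\,m_\chi+4\delta' .
\]
Since $\int_\TT g_\chi=1$, we also get
$\int_\TT|g_\chi-m_\chi|\le8\delta'+\bigl|\int_\TT m_\chi-1\bigr|$, which
is at most $\delta$ for large $Q$.
\end{proof}

\section{Rearranging blocks}\label{sec:blocks}

Our plan is to cut large blocks out of a given field, and to reassemble
cyclic shifts of them as dictated by a sequence from
Proposition~\ref{prop:spectra}. This hardly changes the local statistics.
If each frequency is then occupied by just $q$ Fourier modes, and the
coefficients of $F$ at these modes form a basis of $\CC^q$, any other
observable is a linear function of $F$ at this frequency. The next lemma
selects the modes in such a way that the spectral density of $F$ is
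essentially not increased.

\begin{lemma}\label{lem:frames}
Along a sequence $N\to\infty$, let $(X_l,Y_l)$ be a family of $N$ or
$N-1$ points in $\CC^q\times\CC$, depending on $N$. Suppose that its
empirical distribution converges weakly to the law of a centred,
circularly symmetric Gaussian vector $(X,Y)$, with $\Sigma=\EE\,XX^*$
positive definite. Suppose also that $\frac1N\sum_l X_lX_l^*\to\Sigma$
and that $\frac1N\sum_l|Y_l|^2$ is bounded. Then, for $\varepsilon>0$ and
all large $N$, there is a random vector $(M_l)$ with finitely many
values, $M_l\ge0$ and $\EE M_l=1$, such that
\[
   \frac1N\sum_l M_l\,X_lX_l^*\,\le\,(1+\varepsilon)\,\Sigma
   \ \text{ surely},\qquad
   \EE\,\Bigl|\frac1N\sum_l M_l\,\Sigma^{-1/2}X_l\,\overline{Y_l}\Bigr|^2
   \ge\,\EE|Y|^2-\varepsilon .
\]
\end{lemma}

\begin{proof}
We may assume $\Sigma=I$, so that $q_N:=\frac1N\sum_l|X_l|^2\to q$. Pick
an index $l$ with probability $|X_l|^2/(Nq_N)$, and put
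$(\tilde X_l,\tilde Y_l)=(X_l,Y_l)/|X_l|$. The convergence of second
moments makes $|X_l|^2$ uniformly integrable for the empirical
distributions. So, the law of $(\tilde X_l,\tilde Y_l)$ converges weakly
to the law $\beta$ of $(X,Y)/|X|$ under the weight $|X|^2/q$. The first
marginal of $\beta$ is uniform on the unit sphere of $\CC^q$, and its
second marginal has second moment $\EE|Y|^2/q$.

Let $(f_1,\ldots,f_q)$ be a Haar distributed orthonormal basis of
$\CC^q$, and choose random $y_i$ such that each $(f_i,y_i)$ has law
$\beta$. By weak convergence, we can couple these with random indices
$l_1,\ldots,l_q$, each distributed as above, such that
$(\tilde X_{l_i},\tilde Y_{l_i})-(f_i,y_i)\to0$ in probability. The event
$E$ that $\sum_i\tilde X_{l_i}\tilde X_{l_i}^*\le(1+\varepsilon/2)I$ then
has probability tending to $1$. Define
\[
   M_l'\,=\,1_E\;\frac{Nq_N}{q\,|X_l|^2}\;\#\{i\mid l_i=l\},
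   \qquad b_l\,=\,1-\EE M_l',\qquad M_l\,=\,M_l'+b_l ,
\]
with $M_l'=0$ when $X_l=0$. Then, $0\le b_l\le1$ and
$\frac1N\sum_l b_l|X_l|^2=q_N(1-\PP(E))\to0$. Since
$\frac1N\sum_l M_l'X_lX_l^*=1_E\frac{q_N}{q}\sum_i
\tilde X_{l_i}\tilde X_{l_i}^*$, the first claim follows. By the
Cauchy--Schwarz inequality, $\frac1N\sum_l b_lX_l\overline{Y_l}\to0$.
Therefore, $\frac1N\sum_l M_lX_l\overline{Y_l}$ converges in law to
$\sum_i f_i\,\overline{y_i}$. The mean square of this vector is
$\sum_i\EE|y_i|^2=\EE|Y|^2$, and Fatou's lemma gives the second claim.
\end{proof}

We can now carry out the main construction. In view of
Section~\ref{sec:poisson}, we allow countable alphabets.

\begin{prop}\label{prop:main}
Let $A$ be finite or countable, and let $\mu$ be an invariant probability
measure on $A^{\ZZ^d}$. Assume that $F(w)$ has mean zero and a continuous
spectral density $\rho\ge\eta I$ under $\mu$, with $\eta>0$. Let $r$ be a
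bounded real local function with $\mu(r)=0$. Then, there is a sequence of
jointly stationary pairs of fields $(v,R)$, with $v_x\in A$ and real
$R_x$ bounded by $\|r\|_\infty$, along which the following holds.
\begin{enumerate}
\item On every finite set of sites, the law of $v$ tends to that given by
$\mu$ in total variation. The first and second moments of $F(v_0)$ tend
to their values under $\mu$.
\item $\PP\bigl(R_0\ne r(v)\bigr)\to0$.
\item $F(v)$ has a spectral density $\rho_v\le(1+o(1))\,\rho$, uniformly
on $\TT^d$.
\item $\liminf\,\sum_x\bigl|\Cov\bigl(F(v_x),R_0\bigr)\bigr|^2
\ge2^{-d}\,\eta\,\|r\|_\mu^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $0<\varepsilon<\frac12$, we choose parameters $L$, $N$ and
$\delta$, in this order, and construct one pair. The sequence is obtained
by letting $\varepsilon\to0$.

\smallskip
\emph{The block size.} Identify $\Lambda=\{0,\ldots,L-1\}^d$ with
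$\Gamma=(\ZZ/L\ZZ)^d$, and put $\Delta(y)=\prod_i(1-|y_i|/L)_+$. For
$j\in\Gamma$, with $C$ from \eqref{eq:density}, let
\[
   \rho_j\,=\sum_{y\in\ZZ^d}\Delta(y)\,C(y)\,\ee(-j\cdot y/L),\qquad
   \psi_j(\xi)\,=\,L^{-d}\sum_{y\in\ZZ^d}\Delta(y)\,
   \ee\bigl(y\cdot(j/L-\xi)\bigr).
\]
Here, $\rho_j$ is the Fej\'er mean of $\rho$ at $j/L$. So,
$\rho_j\ge\eta I$, and $\rho_j-\rho(j/L)\to0$ uniformly as $L\to\infty$.
The numbers $\psi_j(\xi)$ form a probability vector on $\Gamma$. It
concentrates on those $j$ with $j/L$ near $\xi$, uniformly in $\xi$,
because $\sum_j\psi_j(\xi)\,\ee(j_i/L-\xi_i)=1+O(1/L)$ for each $i$. We
can thus fix $L\ge1/\varepsilon$ with
\begin{equation}\label{eq:fejer}
   \sum_{j\in\Gamma}\psi_j(\xi)\,\rho_j\,\le\,(1+\varepsilon)\,\rho(\xi)
   \qquad\text{for all }\xi\in\TT^d .
\end{equation}

\smallskip
\emph{The list of blocks.} Let $r$ depend on the sites in the finite set
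$V\ni0$. For $u\in A^\Lambda$ and $s\in\Lambda$, put
$r_s(u)=r(\alpha^su)$ if $s+V\subset\Lambda$, and $r_s(u)=0$ otherwise.
Define
\[
   X^u(j)\,=\,L^{-d/2}\sum_{s\in\Lambda}F(u_s)\,\ee(-j\cdot s/L),\qquad
   Y^u(j)\,=\,L^{-d/2}\sum_{s\in\Lambda}r_s(u)\,\ee(-j\cdot s/L).
\]
When $u$ is drawn from the marginal $\mu_\Lambda$, both are centred, and
$\EE\,X^u(j)X^u(j)^*=\rho_j$. The numbers $\sigma_j^2=\EE|Y^u(j)|^2$
satisfy
\begin{equation}\label{eq:energy}
   L^{-d}\sum_{j}\sigma_j^2\,=\,\bigl(1-O(1/L)\bigr)\,\|r\|_\mu^2 .
\end{equation}
For odd $N$, draw independent blocks $u^a$ from $\mu_\Lambda$, with
$a\in\ZZ/N\ZZ$, and set
\[
   (X_{j,l},Y_{j,l})\,=\,N^{-1/2}\sum_a
   \bigl(X^{u^a}(j),Y^{u^a}(j)\bigr)\,\ee(-la/N),\qquad l\in\ZZ/N\ZZ .
\]
Fix $j$. For non-zero $l\ne\pm l'$, the vectors with indices $l$ and $l'$
have the joint real covariance of two independent copies of a circularly
symmetric Gaussian vector $(X,Y)$, which has the Hermitian covariance of
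$(X^u(j),Y^u(j))$. By Lindeberg's theorem, they converge in law to such a
pair, uniformly in $l$ and $l'$. A computation of mean and variance now
shows that the empirical distribution of $(X_{j,l},Y_{j,l})_l$ converges
weakly, in probability, to the law of $(X,Y)$; compare \cite{FL}. By
Parseval's identity and the law of large numbers,
$\frac1N\sum_lX_{j,l}X_{j,l}^*\to\rho_j$ and
$\frac1N\sum_l|Y_{j,l}|^2\to\sigma_j^2$ in probability. The term
$(j,l)=(0,0)$ is negligible here, and we omit it from all sums from now
on.

We may thus fix a list of blocks for each odd $N$ such that all these
limits hold, and such that the empirical distribution of the blocks, and
the empirical first and second moments of each $F(u_s)$, tend to their
values under $\mu_\Lambda$. Choose $N$ so large that the latter errors
are below $\varepsilon$, and that Lemma~\ref{lem:frames} applies for
every $j$, with $\Sigma=\rho_j$. It provides random vectors
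$(M_{j,l})_l$, which we take to be independent for different $j$.

\smallskip
\emph{The field.} Let $H=\Gamma\times\ZZ/N\ZZ$, with characters
$(s,a)\mapsto\ee(j\cdot s/L+la/N)$. Apply Proposition~\ref{prop:spectra}
to $(M_{j,l})$, and define
\[
   P_j(t)\,=\,\frac1N\sum_lg_{j,l}(t)\,X_{j,l}X_{j,l}^*,\qquad
   B_j(t)\,=\,\frac1N\sum_lg_{j,l}(t)\,X_{j,l}\,\overline{Y_{j,l}} .
\]
All other data being fixed, we take $\delta$ so small that, for all $j$,
\[
   P_j\le(1+2\varepsilon)\,\rho_j\ \text{ on }(0,\tfrac12)
   \qquad\text{and}\qquad
   2\int_0^{1/2}\bigl|\rho_j^{-1/2}B_j\bigr|^2\dd t
   \,\ge\,\sigma_j^2-2\varepsilon .
\]
Since $F$ and $r$ are real and $g_{\bar\chi}(t)=g_\chi(-t)$, we have
$P_j(-t)=\overline{P_{-j}(t)}$, $B_j(-t)=\overline{B_{-j}(t)}$ and
$\rho_j=\overline{\rho_{-j}}$. Therefore,
\begin{equation}\label{eq:PB}
   P_j\le(1+2\varepsilon)\,\rho_j\ \text{ a.e.\ on }\TT
   \qquad\text{and}\qquad
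   \sum_j\int_\TT|B_j|^2\dd t\,\ge\,\eta\sum_j(\sigma_j^2-2\varepsilon).
\end{equation}

Tile $\ZZ^d$ by the boxes $Lz+\Lambda$ with $z\in\ZZ^d$. Group them into
\emph{chains}, where two boxes belong to the same chain if their indices
differ by an element of $2\ZZ\eone$. Number the boxes of each chain
consecutively by $n\in\ZZ$, and give each chain an independent copy of
$(\varphi_n)$. If $x$ has position $s\in\Lambda$ in the $n$th box of its
chain, put
\[
   v_x\,=\,u^a_{s'}\quad\text{and}\quad R_x\,=\,r_{s'}(u^a),
   \qquad\text{where }(s',a)=\varphi_n+(s,0)\in H .
\]
The law of this pair is invariant under $L\ZZ^d$. Translate it by an
independent uniform element of $\Lambda$ to make it stationary.

At the origin, $s$, $s'$ and $a$ are independent and uniform. For a fixed
finite set $V'$, both $s+V'$ and $s'+V'$ lie in $\Lambda$ with
probability $1-O(1/L)$. In this case, $v_x=u^a_{s'+x}$ for all $x\in V'$.
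Moreover, $v_0=u^a_{s'}$ always holds. This proves (1) and (2).

\smallskip
\emph{The covariances.} The sites $0$ and $x$ can only lie in the same
chain if $x=2Ln\eone+y$ with $n\in\ZZ$ and $y\in(-L,L)^d$. This
representation is unique, and the two sites then share a chain with
probability $\Delta(y)$. Different chains are independent, and the means
do not depend on the random translation. As functions of $(s,a)\in H$,
the quantities $F(u^a_s)$ and $r_s(u^a)$ have the Fourier coefficients
$|H|^{-1/2}X_{j,l}$ and $|H|^{-1/2}Y_{j,l}$. Also,
$\EE\,\chi(\varphi_n)\overline{\chi'(\varphi_0)}=0$ for $\chi\ne\chi'$,
by the invariance under constants. For $x$ as above, we thus find
\begin{align*}
   \Cov\bigl(F(v_x),F(v_0)\bigr)\,&=\,\Delta(y)\,L^{-d}\sum_j
      \ee(j\cdot y/L)\int_\TT\ee(nt)\,P_j(t)\dd t ,\\
   \Cov\bigl(F(v_x),R_0\bigr)\,&=\,\Delta(y)\,L^{-d}\sum_j
      \ee(j\cdot y/L)\int_\TT\ee(nt)\,B_j(t)\dd t ,
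\end{align*}
while both covariances vanish for all other $x$. The first formula says
that
\[
   \rho_v(\xi)\,=\sum_j\psi_j(\xi)\,P_j(2L\xi_1).
\]
By \eqref{eq:fejer} and \eqref{eq:PB}, this is at most
$(1+4\varepsilon)\rho(\xi)$, which is (3). For the second formula, note
that the sum of $\Delta(y)^2$ over the residue class of $s\in\Lambda$
modulo $L$ equals
\[
   \prod_i\bigl((1-s_i/L)^2+(s_i/L)^2\bigr)\,\ge\,2^{-d}.
\]
Parseval's identity on $\ZZ\times\Gamma$ thus gives
\[
   \sum_x\bigl|\Cov\bigl(F(v_x),R_0\bigr)\bigr|^2\,\ge\,
   2^{-d}L^{-d}\sum_j\int_\TT|B_j|^2\dd t ,
\]
and (4) follows from \eqref{eq:energy} and \eqref{eq:PB}.
\end{proof}

\section{The dynamical spectrum of typical lattice systems}

The fields just constructed do not lie in the homometry class. However,
Proposition~\ref{prop:main}(3) means that, after a slight damping, their
diffraction is nowhere too strong. Missing intensity can be supplied by
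plane waves.

Let $S$ be an integrable function on $\TT^d$ whose values are positive
semi-definite $q\times q$ matrices, with $S(-\xi)=\overline{S(\xi)}$.
Writing $S(\xi)$ as the sum of the rank one matrices formed from the
columns of $S(\xi)^{1/2}$, one obtains a random pair
$(\xi,\zeta)\in\TT^d\times\CC^q$ with $|\zeta|^2=2\int\tr S$ and
$\EE\,[\zeta\zeta^*1_U(\xi)]=2\int_US$ for all Borel sets $U$. With an
independent uniform $y\in\TT$, the field
\begin{equation}\label{eq:wave}
   \gamma_x\,=\,\Real\bigl(\zeta\,\ee(x\cdot\xi+y)\bigr)
\end{equation}
has mean zero and spectral density $S$, and it satisfies
$|\gamma_x|^2\le2\int\tr S$.

From here on, $A$, $p$ and $F$ are again as in the definition of
$\cH(C)$.

\begin{lemma}\label{lem:correct}
Let $C$ be admissible, and let $(v,R)$ be a sequence as in
Proposition~$\ref{prop:main}$, for some $\mu\in\cH(C)$. Using independent
extra randomness, one can construct fields $w$ with laws in $\cH(C)$ and
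numbers $a\to1$ such that, for all $x$,
\[
   \PP(w_x\ne v_x)\to0\qquad\text{and}\qquad
   \EE\bigl(F(w_x)\mid v,R\bigr)\,=\,a\,\bigl(F(v_x)-\EE F(v_x)\bigr).
\]
\end{lemma}

\begin{proof}
Let $p_v$ be the law of $v_0$, so that $p_v\to p$. Choose positive
numbers $\tau\to0$ with $(1-\tau)p_v\le p$ and
$\rho':=(1-\tau)^2\rho_v\le\rho$. Replace each $v_x$, independently and
with probability $\tau$, by a sample from $(p-(1-\tau)p_v)/\tau$. The
resulting field $v'$ has marginal $p$, and
$\EE(F(v'_x)\mid v,R)=(1-\tau)(F(v_x)-\EE F(v_x))$. For $x\ne0$, its
covariances are those that belong to $\rho'$.

By Proposition~\ref{prop:main}(1), $\int\tr(\rho-\rho')\to0$. Choose
positive numbers $\beta\to0$ so slowly that
$S=(1-\beta)(\rho-\rho')/(\beta\eta)$ still satisfies $\int\tr S\to0$.
Given the field \eqref{eq:wave}, draw letters $z_x$ independently, where
$b\in A$ has probability $p(b)\bigl(1+F(b)\cdot\gamma_x\bigr)$. This is a
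probability vector once $\int\tr S$ is small. The conditional mean of
$F(z_x)$ is $\gamma_x$. So, $z$ has marginal $p$, and its covariances for
$x\ne0$ are those that belong to $S$.

Make one global choice: let $w$ be $v'$ with probability $1-\beta$, an
independent sample from $\mu_1$ with probability $\beta(1-\eta)$, and an
independent copy of $z$ with probability $\beta\eta$. Then, $w$ has
marginal $p$, which fixes its covariance at $x=0$. For $x\ne0$, its
covariances are those of
\[
   (1-\beta)\,\rho'+\beta\rho+\beta\eta\,S\,=\,\rho .
\]
The claims hold with $a=(1-\beta)(1-\tau)$.
\end{proof}

Everything is now in place for our main result.

\begin{theorem}\label{thm:main}
Let $A$ be finite, let $p$ be a strictly positive probability vector on
$A$, and let $F\colon A\to\RR^q$ have mean zero and covariance matrix $I$
under $p$. Let $C$ be an admissible covariance function on $\ZZ^d$. Then,
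the measures $\mu\in\cH(C)$ for which
\[
   \{1\}\,\cup\,\{F_i(w_x)\mid1\le i\le q,\ x\in\ZZ^d\}
\]
is a Riesz basis of $L^2(\mu)$ form a dense $G_\delta$ in $\cH(C)$. For
each of them, the shift has Lebesgue spectrum of multiplicity exactly $q$
on the orthogonal complement of the constants. In particular, it is
mixing.
\end{theorem}

\begin{proof}
We use Lemma~\ref{lem:baire}, with $\cA$ the local functions and $\cL$
the span of $1$ and the $F_i(w_x)$. Let $\eta I\le\rho\le\kappa I$. Given
$\mu$ and $r$, take the sequence $(v,R)$ from
Proposition~\ref{prop:main} and the fields $w$ from
Lemma~\ref{lem:correct}. Their laws $\mu_k$ lie in $\cH(C)$ and tend to
$\mu$. We have
\[
   \Cov\bigl(F(w_x),R_0\bigr)\,=\,a\,\Cov\bigl(F(v_x),R_0\bigr)
   \qquad\text{and}\qquad\|r(w)-R_0\|_2\,\longrightarrow\,0 .
\]
By \eqref{eq:bessel} and Proposition~\ref{prop:main}(4), this implies
\begin{equation}\label{eq:constant}
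   \liminf_k\|\Pi_{\mu_k}r\|^2_{\mu_k}\,=\,\liminf\|\Pi R_0\|_2^2
   \,\ge\,2^{-d}\,\frac{\eta}{\kappa}\,\|r\|^2_\mu .
\end{equation}
So, $\cL$ is dense in $L^2(\mu)$ on a dense $G_\delta$. By
\eqref{eq:riesz}, density is equivalent to the basis property. The basis
gives a bounded invertible intertwiner from $\ell^2(\ZZ^d)^q$ onto the
functions of mean zero, and the unitary part of its polar decomposition
is again an intertwiner. Mixing follows from the Riemann--Lebesgue lemma.
\end{proof}

Since these measures are ergodic, almost all of their realisations have
the prescribed autocorrelation, and the statement is equally a generic
one among the ergodic members of the class. The simplest case is
$A=\{\pm1\}$, with $p$ uniform, $F(b)=b$ and $\rho=1$.

\begin{coro}\label{cor:coin}
For every $d\ge1$, a generic invariant measure $\mu$ on
$\{\pm1\}^{\ZZ^d}$ with the autocorrelation of fair coin tossing has
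$\{1\}\cup\{w_x\mid x\in\ZZ^d\}$ as an orthonormal basis of $L^2(\mu)$.
Its Dirac combs almost surely have diffraction $\lambda$, and the shift
has simple Lebesgue spectrum. \qed
\end{coro}

\begin{remark}
For the same $A$, $p$ and $F$, every even continuous function
$\rho>\frac12$ of integral $1$ is admissible. Indeed, the construction of
$z$ in Lemma~\ref{lem:correct} works whenever $\int S\le\frac12$, and
$S=(\rho-\min\rho)/(1-\eta)$ provides $\mu_1$ when $\eta$ is small.
\end{remark}

\begin{remark}
Continuity of $\rho$ alone is not enough. For $d=1$, the dimer model of
\cite{BE} has weights $\pm1$ and $\rho(\xi)=1-\cos(2\pi\xi)$. For
\emph{every} measure in its class, $w_1+\cdots+w_n$ has variance $1$ for
all $n$. Hence, $w_0=f\circ\alpha-f$ for some real $f\in L^2$, and
$\exp(i\pi f)$ is an eigenfunction with eigenvalue $-1$ that does not
show up in the diffraction.
\end{remark}

For the Bernoulli class, the constant in \eqref{eq:constant} does not
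depend on the alphabet. This lets us pass to continuous local degrees of
freedom, such as the unit circle used in \cite{BW}.

\begin{theorem}\label{thm:pairwise}
Let $A$ be a compact metric space, with a probability measure $p$ that is
not a point mass. Let $\cC$ be the set of invariant measures on
$A^{\ZZ^d}$ whose coordinates are pairwise independent with law $p$.
Then, for all $\mu$ in a dense $G_\delta$ of $\cC$, every $f\in L^2(\mu)$
has a unique orthogonal expansion
\[
   f(w)\,=\,\mu(f)+\sum_{x\in\ZZ^d}f_x(w_x),
   \qquad\text{with } f_x\in L^2(p)\text{ and } p(f_x)=0 .
\]
\end{theorem}

\begin{proof}
The set $\cC$ is compact. Let $\cA$ consist of the continuous local
functions, and $\cL$ of the finite sums of continuous single-site
functions. By pairwise independence and Lemma~\ref{lem:baire}, it
suffices to verify \eqref{eq:gain}.

Given $\mu$ and $r$, partition $A$ into finitely many Borel cells of
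small diameter, and let $\bar A$ be the set of cells of positive measure.
Choose $F$ on $\bar A$ with $q=|\bar A|-1$. The class $\bar\cH$ with
$\rho=I$ then consists of the pairwise independent fields over $\bar A$
with the induced marginal, and it contains the image $\bar\mu$ of $\mu$.
Any $\nu\in\bar\cH$ lifts to some $\nu^\sharp\in\cC$: at each site,
independently, choose a point of the given cell according to $p$. The map
$\nu\mapsto\nu^\sharp$ is continuous.

Let $\bar r$ be the average of $r$ over these choices, which is a local
function on $\bar A^{\ZZ^d}$. Then,
$\|\Pi_{\nu^\sharp}r\|_{\nu^\sharp}\ge\|\Pi_\nu\bar r\|_\nu$. Apply
\eqref{eq:constant} to $\bar\mu$ and $\bar r-\bar\mu(\bar r)$, with
$\eta=\frac12$ and $\kappa=1$. As the diameters tend to $0$, we have
$\bar\mu^\sharp\to\mu$, $\bar\mu(\bar r)\to0$ and
$\|\bar r\|_{\bar\mu}\to\|r\|_\mu$ by uniform continuity. A diagonal
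choice gives \eqref{eq:gain} with $c=2^{-d-1}$.
\end{proof}

\section{Correlation functions}

When the single-site functions span $L^2$, the three-point correlations
are the structure constants of pointwise multiplication. This has a
strong consequence for the inverse problem.

\begin{theorem}\label{thm:three}
Let $\mu$ belong to the dense $G_\delta$ of Theorem~$\ref{thm:main}$ or
of Theorem~$\ref{thm:pairwise}$. If $\nu$ is any probability measure on
$A^{\ZZ^d}$, invariant or not, that has the same marginals as $\mu$ on
all sets of three sites, then $\nu=\mu$.
\end{theorem}

\begin{proof}
Let $\cL$ be the space of finite sums of bounded real single-site
functions, which is dense in $L^2(\mu)$. The two measures induce the same
inner product on $\cL$. The identity on $\cL$ thus extends to an isometry
$J$ from $L^2(\mu)$ onto the closure of $\cL$ in $L^2(\nu)$.

Let $f$ be a bounded single-site function and $\ell,\ell'\in\cL$. The
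integrals of $f\ell\ell'$ and of $f^2\ell^2$ only involve three sites at
a time, so they agree for $\mu$ and $\nu$. The first of these facts says
that $J(f\ell)$ is the projection of $f\ell\in L^2(\nu)$ onto the closure
of $\cL$. The second says that this projection has the full norm of
$f\ell$. Hence, $J(f\ell)=f\ell$, and by continuity $J(fg)=f\,J(g)$ for
all $g\in L^2(\mu)$. Starting from $J(1)=1$, we see that $J$ fixes every
finite product of bounded single-site functions. Taking inner products
with $1$ shows that $\mu$ and $\nu$ agree on all cylinder sets.
\end{proof}

\begin{remark}
In the setting of Corollary~\ref{cor:coin}, write
$\langle x,y,z\rangle=\int w_xw_yw_z\dd\mu$ as in \cite{BW}. Bessel's
inequality gives $\sum_z\langle0,x,z\rangle^2\le1$ for $x\ne0$. Equality
for all $x\ne0$ means that the closed span of $1$ and the coordinates is
stable under multiplication by each $w_x$, and is thus equivalent to the
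basis property. For coin tossing, the sum always vanishes. For
Ledrappier's shift, it equals $1$ at the special points $x=2^n\eone$. For
a typical system with the same diffraction, it equals $1$ at every
$x\ne0$.
\end{remark}

\section{The Poisson class}\label{sec:poisson}

The lattice is not essential. Let $\Omega$ be the Polish space of locally
finite counting measures on $\RR^d$, with the vague topology, and put
$\omega_\circ(f)=\omega(f)-\int f\dd\lambda$. Let $\cP$ be the set of
translation invariant probability measures $\mu$ on $\Omega$ with
\begin{equation}\label{eq:poisson}
   \int_\Omega\omega_\circ(f)^2\dd\mu(\omega)\,=\int_{\RR^d}f^2\dd\lambda
   \qquad\text{for all real } f\in C_c(\RR^d).
\end{equation}
Testing with widely spread $f$ shows that the intensity is $1$. So, these
are the point processes with the first two moments of the Poisson process
of unit intensity. The ergodic ones almost surely have its diffraction
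$\delta_0+\lambda$; see \cite{BBM}. By \eqref{eq:poisson}, the map
$f\mapsto\omega_\circ(f)$ extends to an isometry from $L^2(\RR^d)$ into
$L^2(\mu)$. For the Poisson process itself, its range is just the first
of infinitely many Wiener--It\^o chaoses.

\begin{theorem}\label{thm:poisson}
The space $\cP$ is Polish. For all $\mu$ in a dense $G_\delta$ of $\cP$,
the isometry $f\mapsto\omega_\circ(f)$ maps $L^2(\RR^d)$ onto the
functions of mean zero in $L^2(\mu)$. In particular, the translation
action of\/ $\RR^d$ then has simple Lebesgue spectrum.
\end{theorem}

\begin{proof}
The left side of \eqref{eq:poisson} is lower semicontinuous in $\mu$. The
invariant measures that satisfy \eqref{eq:poisson} with $\le$ thus form a
closed set. Within it, equality is a $G_\delta$ condition for each $f$,
and it suffices to impose it for a countable $L^2$-dense set of $f$.
Hence, $\cP$ is a $G_\delta$.

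Let $\cA$ consist of the bounded continuous functions that only depend on
the restriction of $\omega$ to a bounded set. It contains the rational
polynomials in the functions $\exp(-\omega(f))$, with $f\ge0$ from a
suitable countable subset of $C_c(\RR^d)$, and these are dense in every
$L^2(\mu)$. Let $\cL$ be spanned by $1$ and the $\omega_\circ(f)$ with
$f\in C_c(\RR^d)$. On $\cP$, the second moment of $\omega_\circ(f)$ is
constant, so that $\omega_\circ(f)$ is uniformly integrable. This gives
the continuity required in Lemma~\ref{lem:baire}, and it remains to
verify \eqref{eq:gain}.

Given $\mu$ and $r$, fix a small $b>0$ and put $h=b^d<1$. The numbers of
points in the cubes $b\,(x+[0,1)^d)$ form a field over
$\{0,1,2,\ldots\}$, with law $\bar\mu$ say. They are uncorrelated, with
mean and variance $h$. Let $F(n)=(n-h)/\sqrt h$ and
$\bar r(n)=r(\sum_xn_x\delta_{bx})$, and apply
Proposition~\ref{prop:main} to $\bar r-\bar\mu(\bar r)$, with
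$\rho=\eta=1$.

We correct the resulting fields $v$ much as in Lemma~\ref{lem:correct}.
Their means $h_v$ tend to $h$. Choose $\tau\to0$ with $0\le\tau<1$ and
$(1-\tau)h_v\le h$. Delete each particle independently with probability
$\tau$, and add independent Poisson variables to restore the mean $h$.
The new field $v'$ has spectral density $h+s$, where
$s=(1-\tau)^2(h\rho_v-h_v)$. By Proposition~\ref{prop:main}, there are
positive numbers $\beta\to0$ with $s\le\beta^2$ and $\int s\ge-\beta^2$.
Let $w$ be the mixture of the following three fields, all of mean $h$,
the last two being independent of $(v,R)$.
\begin{itemize}
\item With probability $1-2\beta$, take $v'$.
\item With probability $\beta$, take an i.i.d.\ field of variance
$h-(1-2\beta)\beta$. Once $\beta\le h^2$, its marginal can be obtained by
mixing a Bernoulli and a Poisson law of mean $h$.
\item With probability $\beta$, take conditionally independent Poisson
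variables with means $h+\gamma_x$, where $\gamma$ is the field
\eqref{eq:wave} for $S=(1-2\beta)(\beta^2-s)/\beta$. As
$\int S\le2\beta$, these means are eventually positive. The spectral
density is $h+S$.
\end{itemize}
The spectral density of $w$ is
$h+(1-2\beta)\bigl(s-\beta^2+(\beta^2-s)\bigr)=h$. Both conclusions of
Lemma~\ref{lem:correct} hold, with $a=(1-2\beta)(1-\tau)$. Using
\eqref{eq:bessel} as before, we see that
$c_x=\Cov\bigl(w_x,\bar r(w)\bigr)$ satisfies
\begin{equation}\label{eq:cx}
   \liminf\;h^{-1}\sum_xc_x^2\,\ge\,2^{-d}\Var_{\bar\mu}(\bar r).
\end{equation}

Now pick $o$ uniformly from $[0,1)^d$, and place $w_x$ independent
uniform points in the cube $b\,(x-o+[0,1)^d)$, for each $x$. This gives a
stationary point process $\omega$. Since $\EE\,w_xw_y=h^2$ for $x\ne y$
and $\EE\,w_x(w_x-1)=h^2$, its law lies in $\cP$. With
$T(t)=\prod_i(1-|t_i|)_+$, we find
\[
   \EE\bigl(\bar r(w)\,\omega_\circ(f)\bigr)\,=\int fG\dd\lambda,
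   \qquad\text{where } G(t)\,=\,h^{-1}\sum_xc_x\,T(t/b-x).
\]
The Gram matrix of the integer translates of $T$ has the symbol
$\prod_i\frac13(2+\cos2\pi\xi_i)\ge3^{-d}$, so that
$\|G\|_2^2\ge3^{-d}h^{-1}\sum_xc_x^2$. The projection of $r(\omega)$ onto
the closure of $\cL$ has norm at least
$\|G\|_2-\|r(\omega)-\bar r(w)\|_2$.

For fixed $b$, the law of $w$ tends to $\bar\mu$ in total variation on
finite sets of sites. So, the law of $\omega$ and the number
$\|r(\omega)-\bar r(w)\|_2$ converge to their counterparts for
$w\sim\bar\mu$. In that case, both $\omega$ and $\sum_xw_x\delta_{bx}$
arise from one sample of $\mu$ by moving each point by at most
$2b\sqrt d$. As $b\to0$, the limiting law thus tends to $\mu$, the
limiting error tends to $0$, and $\Var_{\bar\mu}(\bar r)\to\|r\|_\mu^2$.
By \eqref{eq:cx}, a diagonal choice gives \eqref{eq:gain} with
$c=6^{-d}$.
\end{proof}

\section{Further remarks and outlook}

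The familiar systems with pure Lebesgue diffraction all hide part of
their dynamical spectrum. The Rudin--Shapiro system hides eigenvalues,
while coin tossing and Ledrappier's shift hide infinitely many further
Lebesgue components. Corollary~\ref{cor:coin} shows that, in the sense of
category, they are all exceptional within their homometry class. Our
proof does not single out any particular typical member, and an explicit
one, perhaps of arithmetic origin, would be welcome. The finite
analogues are the Legendre and shift register sequences, whose cyclic
shifts are nearly orthogonal and span all functions on the orbit.

Two questions seem natural. The continuity of $\rho$ was needed for the
pointwise bound \eqref{eq:fejer}, and we do not know what happens for
merely integrable densities. One can also fix more correlations. If all
correlations up to order $2n$ agree with those of coin tossing, the
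products of at most $n$ distinct coordinates are orthonormal.
Corollary~\ref{cor:coin} says that they are generically complete for
$n=1$. We do not know whether they can be complete for any $n\ge2$.

\end{document}
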